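\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fM}{\mathfrak M}
\newcommand{\hL}{\hat{\mathcal L}}
\newcommand{\hO}{{\hat\Omega}}
\newcommand{\hR}{\hat R}
\newcommand{\tR}{\tilde R}
\newcommand{\sm}{\mathsf m}
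\newcommand{\ev}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\ri}{\mathrm i}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\title{Gaussian and Tracy--Widom fluctuations of extremal eigenvalues of Erd\H os--R\'enyi graphs down to the localization threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the extreme nontrivial eigenvalues of the Erd\H os--R\'enyi graph $G(N,p)$ when $d=Np\ge(b_*+\varepsilon)\log N$, where $b_*=1/(\log 4-1)$. We prove that, after a random shift, they converge on the scale $N^{-2/3}$ to the Airy$_1$ point process. For $d\le N^{1/20}$ we also prove that their leading fluctuation is Gaussian and is determined by the number of edges. Both statements were previously known only for $d\ge N^{\varepsilon}$, and the constant $b_*$ is optimal. The results hold for a general class of sparse random matrices.
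\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

This paper concerns the eigenvalues at the spectral edge of sparse random matrices. The main example is the adjacency matrix of the Erd\H os--R\'enyi graph $G(N,p)$, in which any two of $N$ vertices are joined independently with probability $p$. We write $d=Np$, and normalize the matrix so that its limiting spectrum is $[-2,2]$.

When $d$ grows polynomially, the edge is well understood. Tracy--Widom fluctuations were proved for $d\ge N^{2/3+\varepsilon}$ in \cite{EKYY} and for $d\ge N^{1/3+\varepsilon}$ in \cite{LS}. Huang, Landon and Yau \cite{HLY} found that the number of edges shifts the spectral edge by a Gaussian amount of order $(Nd)^{-1/2}$. This exceeds the Tracy--Widom scale $N^{-2/3}$ below $d=N^{1/3}$. Down to $d=N^{2/9+\varepsilon}$, they proved that the extreme eigenvalues are Gaussian, and that for centered matrices the Tracy--Widom law reappears once the shift is removed. He and Knowles \cite{HK} extended the first statement to $d\ge N^\varepsilon$. Using the further random corrections constructed by Lee \cite{Lee}, Huang and Yau \cite{HY} extended the second statement to $d\ge N^\varepsilon$. These extensions rely on expansions in $1/d$ to an order comparable to $\log N/\log d$, and this order has to stay bounded.

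For very sparse graphs the behavior is different. Let
\[
b_*=\frac1{\log4-1}\approx2.59 .
\]
If $d=b\log N$ with $b<b_*$, vertices of degree larger than $2d$ create eigenvalues outside $[-2,2]$, see \cite{ADK1,TY}. Alt, Ducatez and Knowles \cite{ADK3} proved that the extreme eigenvalues are then asymptotically Poisson, with localized eigenvectors and fluctuations on the scale $1/d$. For $b>b_*$ they proved that all eigenvectors are delocalized \cite{ADK2}. To our knowledge, the edge fluctuations have not been determined for any $d$ between $(b_*+\varepsilon)\log N$ and $N^{o(1)}$. In the bulk, universality for such degrees was obtained recently in \cite{HeK,BCHHK}. An optimal local law around the randomly shifted edge is named in \cite{HeK} as the missing ingredient at the edge.

We determine the edge fluctuations in this whole range. Our first main result extends the Gaussian fluctuations to all $d\ge(b_*+\varepsilon)\log N$. Our second main result shows that, for the same degrees, the extreme eigenvalues seen from a random edge converge to the Airy$_1$ point process. In particular their gaps are asymptotically those of the GOE. The transition from Poisson to GOE edge statistics therefore takes place at $b=b_*$.

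The proof uses neither an expansion in $1/d$ nor an optimal local law. As in \cite{HLY}, we evaluate the resolvent at a random point. Our point $\cL$ is real, lies above the spectrum, and is fixed by prescribing $\Tr(\cL-H)^{-2}$. The upper bounds that usually come from rigidity then hold by definition. We consider a combination $W$ of two products of resolvents with $\Tr W=0$, and expand $W_{11}$ by removing one vertex. The unknown location of the edge cancels in $W$, and the remaining effects of sparsity have relative size $o(1)$. No estimate loses a factor $N^\varepsilon$, so this is enough.

The outcome is a translation invariant form of the loop equations. We show that it determines the eigenvalues up to a shift, by reducing it to the characterization of the Airy$_1$ process due to Bourgade and Huang \cite{BH}. Microscopic loop equations were used at the edge of random regular graphs in \cite{HMY}, and were derived by vertex removal in the bulk of $G(N,p)$ in \cite{BCHHK}. We also use a second moment form of fluctuation averaging \cite{EYY}, and the idea of \cite{BMP,BH} that loop equations imply concentration.

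\emph{Organization.} The rest of Section \ref{s:intro} contains the model and the results. In Section \ref{s:rigidity} we locate the extreme eigenvalues relative to $\cL$ and deduce the Gaussian fluctuations. Section \ref{s:airy} proves convergence to the Airy$_1$ process. Section \ref{s:comparison} compares the adjacency matrix with its centered version. The a priori estimates are proved in Appendix \ref{s:app}.

\emph{Conventions.} The constants $C,c>0$ may change from line to line and may depend on the constants of the model. We write $\|\cdot\|_k$ for the $L^k(\bP)$ norm, $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. The coordinate vectors are $e_i$, and $\ev=N^{-1/2}(1,\dots,1)^T$. We always take $N$ sufficiently large.

\subsection{Sparse random matrices}

\begin{definition}[Sparse random matrices]\label{d:H}
Fix $K\ge1$ and $0<\fc<1$. Let $H=(h_{ij})$ be a real symmetric $N\times N$ matrix with zero diagonal. Its entries above the diagonal are independent copies of a random variable $\xi$ with the following properties.
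\begin{enumerate}
\item[(1)] $\bE\xi=0$, $\bE\xi^2=1/N$ and $|\xi|\le K/q$, for a parameter $q\ge\sqrt{\log N}$.
\item[(2)] Independent copies of $\xi$ satisfy $\bP(\xi_1^2+\dots+\xi_N^2\ge2-\fc)\le N^{-1-\fc}$.
\end{enumerate}
\end{definition}

Let $A$ be the adjacency matrix of $G(N,p)$, with $(b_*+\varepsilon)\log N\le d\le N/2$. Then
\begin{equation}\label{e:ER}
H=\frac{A-\bE A}{\sqrt{d(1-p)}}
\end{equation}
satisfies Definition \ref{d:H} with $q=\sqrt d$. Indeed, $\sum_j\xi_j^2=1+\frac{1-2p}{1-p}(\mathrm{Bin}(N,p)/d-1)$. By the Chernoff bound, the probability in (2) is at most $e^{-dI(2-\fc)}$ with $I(x)=x\log x-x+1$. Since $I(2)=1/b_*$, condition (2) holds for small $\fc$.

Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $H$, and $\mu_1\ge\dots\ge\mu_N$ those of $A$. Following \cite{HLY}, we put
\[
\cX=\frac1N\sum_{i\ne j}\Big(h_{ij}^2-\frac1N\Big),\qquad \Sigma^2=\Var\cX=2\Big(1-\frac1N\Big)\Var\xi^2 .
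\]
If $\Sigma=0$ we read $\cX/\Sigma$ as $0$. For $\Gamma>0$, let $\cL_\Gamma$ be the unique solution of
\begin{equation}\label{e:defL}
\frac1N\Tr(\cL_\Gamma-H)^{-2}=\Gamma,\qquad \cL_\Gamma>\lambda_1 .
\end{equation}

\subsection{Main Results}

We start with the local law that serves as our input. Let $G(z)=(H-z)^{-1}$ and $\beta_i=\sum_jh_{ij}^2$, and let $m_{sc}$ be the Stieltjes transform of the semicircle law.

\begin{theorem}[{\cite[Theorem 3.1]{ADK2}}]\label{t:locallaw}
Fix $\kappa,D>0$. Let $H$ be real symmetric with zero diagonal. Suppose that its entries above the diagonal are independent, centered, of variance $1/N$, and bounded by $\kappa^{-1}(\log N)^{-1/2}$. Outside an event of probability $O(N^{-D})$, the bound $\max_i\beta_i\le2-\kappa$ implies
\[
\max_i\Big|G_{ii}(z)+\frac1{z+\beta_im_{sc}(z)}\Big|+\Big|\frac1N\Tr G(z)-m_{sc}(z)\Big|\le C(\log N)^{-1/7}
\]
for all $z=E+\ri\eta$ with $|E|\ge\kappa$ and $N^{-1+\kappa}\le\eta\le1$.
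\end{theorem}

Our first result identifies the leading fluctuation.

\begin{theorem}\label{t:gauss}
Let $H$ be as in Definition \ref{d:H}, with $q\le N^{1/40}$ and $\bE\xi^4\ge\fc/(Nq^2)$. There is a deterministic $L=2+o(1)$ such that, for every fixed $k$,
\[
\sqrt N q\,(\lambda_k-L-\cX)\to0\quad\text{in probability}.
\]
In particular, $(\lambda_k-L)/\Sigma$ converges in law to $\mathcal N(0,1)$.
\end{theorem}

\begin{corollary}\label{c:gauss}
Fix $\varepsilon>0$ and let $(b_*+\varepsilon)\log N\le d\le N^{1/20}$. Then
\[
\sqrt{N/2}\,\big(\mu_2-\operatorname{median}(\mu_2)\big)\to\mathcal N(0,1)\quad\text{in law}.
\]
\end{corollary}

Larger degrees, up to the crossover at $N^{1/3}$, are the subject of \cite{HK,HLY}. Our second result needs no such upper bound. Let $\mathsf a_1>\mathsf a_2>\cdots$ be the points of the Airy$_1$ process, so that $\mathsf a_1$ has the GOE Tracy--Widom law.

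\begin{theorem}\label{t:airy}
Let $H$ be as in Definition \ref{d:H}. There is a deterministic sequence $\gamma_N\to0$ such that the random edge
\[
\tilde L=\cL_\Gamma-\frac1{4\Gamma^2},\qquad \Gamma=\gamma_NN^{1/3},
\]
satisfies, for every fixed $k$,
\[
N^{2/3}(\lambda_1-\tilde L,\dots,\lambda_k-\tilde L)\to(\mathsf a_1,\dots,\mathsf a_k)\quad\text{in law}.
\]
The left side is asymptotically independent of $\cX/\Sigma$.
\end{theorem}

\begin{corollary}\label{c:airy}
Fix $\varepsilon>0$ and let $(b_*+\varepsilon)\log N\le d\le N/2$. Let $\tilde L$ be the random edge of \eqref{e:ER}. For every fixed $k$,
\[
N^{2/3}\Big(\frac{\mu_{i+1}+p}{\sqrt{d(1-p)}}-\tilde L\Big)_{1\le i\le k}\to(\mathsf a_i)_{1\le i\le k}\quad\text{in law}.
\]
In particular, $N^{2/3}(\mu_2-\mu_3)/\sqrt{d(1-p)}$ converges in law to $\mathsf a_1-\mathsf a_2$.
\end{corollary}

The corresponding statements hold at the lower edge, since $-H$ also satisfies Definition \ref{d:H}.

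\begin{remark}
By \cite{ADK3}, the constant $b_*$ cannot be lowered in either corollary. We do not treat the window $d=(b_*+o(1))\log N$. Unlike \cite{HLY,HY}, we obtain no polynomial rate of convergence, and our random edge is defined by \eqref{e:defL} instead of by polynomials in the entries.
\end{remark}

\section{Edge Rigidity for Sparse Random Matrices}\label{s:rigidity}

In this section we show that $\cL_\Gamma$ lies at distance of order $\Gamma^{-2}$ from the spectrum. All estimates are uniform in $N^{1/4}\le\Gamma\le N^{1/3}$. We abbreviate
\[
\cL=\cL_\Gamma,\quad R=(\cL-H)^{-1},\quad g_i=R_{ii},\quad \theta=\sqrt{\Gamma/N},\quad \nu=\Gamma\theta .
\]
Then $R$ is positive definite, $\Tr R^2=N\Gamma$, $\|R\|\le N\theta$ and $\Gamma^{-1}\le\nu\le1$.

We will compare $H$ with its minors. We therefore let $H$ have any \emph{admissible} size $n$, meaning $N-O(\log N)\le n\le N+1$. The law of $\xi$ and all normalizations by $N$ stay unchanged. Let $\hat H$ be the minor obtained by deleting the first row and column. A hat on any quantity means that it is computed from $\hat H$; for example, $\hR=(\hL-\hat H)^{-1}$. Iterating $O(\log N)$ times gives the following principle. If $0\le a_n\le N^C$ and $b\ge N^{-C}$, then
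\begin{equation}\label{e:iterate}
a_n\le b+o(1)\,a_{n-1}\ \text{ for all admissible }n\quad\Longrightarrow\quad a_n\le3b\ \text{ for all admissible }n .
\end{equation}

Put $\sm(E)=|m_{sc}(E)|$ for $E\ge2$ and $\sm(E)=1$ for $E<2$. The next proposition is all that we need from Theorem \ref{t:locallaw}. It is proved in Appendix \ref{s:app}.

\begin{proposition}\label{p:event}
There are a constant $M\ge2$ and, for each admissible size, an event $\Omega$ that is invariant under permutations of the indices and does not depend on $\Gamma$, such that
\begin{equation}\label{e:event}
\bP(\Omega)\to1,\qquad \bP(\hO\setminus\Omega)\le N^{-1-\fc/2},\qquad \bP(\Omega\setminus\hO)=O(N^{-D})\ \text{ for all }D .
\end{equation}
On $\Omega$ we have, with deterministic bounds on the errors,
\begin{equation}\label{e:apriori}
\cL\ge2-o(1),\qquad g_i=\frac1{\cL-\beta_i\sm(\cL)}+o(1)\le M,\qquad \frac1N\Tr R=\sm(\cL)+o(1).
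\end{equation}
\end{proposition}

\begin{theorem}\label{t:scale}
Let $N^{1/4}\le\Gamma\le N^{1/3}/4$, and let
\[
\mathcal A=\big\{\Gamma^2/4\le\|R\|\le16\Gamma^2,\ \ \Tr R^3\ge N\Gamma^3/4\big\}.
\]
Then $\bP(\Omega\setminus\mathcal A)\le C(\nu^2+q^{-4})$.
\end{theorem}

Theorem \ref{t:scale} is proved in Sections \ref{s:average} and \ref{s:proofscale}. We first describe the effect of removing a vertex and derive the Gaussian fluctuations.

\subsection{Removing one vertex}

Let $h=(h_j)_{j\ge2}$ be the first column of $H$. Let $\bE_i$ denote integration over the $i$-th row and column, and let $Q_i=1-\bE_i$. Matrices and vectors indexed by $\{2,\dots,n\}$ are extended by zero. For $w\in[0,1]$ we define
\[
R_w=(\cL+w\Gamma^{-2}-H)^{-1},\qquad B_w=RR_w,\qquad \sigma_w=\frac{\Tr B_w}{N\Gamma}\in(0,1],\qquad W=B_w-\sigma_wB_0 .
\]
Note that $\Tr W=0$. We also put
\[
\rho=\frac{R^3}{\Tr R^3},\qquad \Delta=\frac{N\Gamma^2}{\Tr R^3},\qquad J=N\ip h{\hat\rho h},\qquad \delta=\cL-\hL .
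\]
By Cauchy--Schwarz, $\Delta\le N^{-1}\Tr R\le2$ on $\Omega$. By interlacing, $\delta\ge0$.

A tilde means that $H$ is replaced by $\hat H$ while $\cL$ is kept. Thus $\tR_w=\hR_w(1+\delta\hR_w)^{-1}$, and
\begin{equation}\label{e:tilde}
0\le\hat B_w-\tilde B_w\le2\delta\|\hR\|\,\hR^2 .
\end{equation}
Let $g^w=(R_w)_{11}$ and $v^w=e_1+\tR_wh$. We drop the superscript when $w=0$, so $g=g_1$. The Schur complement formula reads
\begin{equation}\label{e:schur}
R_w=\tR_w+g^wv^w(v^w)^T,\qquad 1/g=\cL-\ip h{\tR h}.
\end{equation}
With $b_w=\ip v{v^w}=1+\ip h{\tilde B_wh}$, it gives $(B_w)_{11}=gg^wb_w$. The resolvent identity gives $g^w=g-w\Gamma^{-2}(B_w)_{11}$. Therefore
\begin{align}
W_{11}&=g^2\big(b_w-\sigma_wb_0-w\Gamma^{-2}g^wb_w^2\big),\label{e:W11}\\
\Tr(B_w-\tilde B_w)&=g\ip h{\tR^2\tR_wh}+g^w\ip h{\tR\tR_w^2h}+gg^wb_w^2,\label{e:trace}\\
N\rho_{11}&\le(1+\delta\|\hR\|)^3\big(g^2J+g^3\hat\Delta\,b_0^2/\Gamma^2\big).\label{e:rho11}
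\end{align}
For the last line we used $(R^3)_{11}=g^2\ip h{\tR^3h}+g^3b_0^2$ and $\Tr R^3\ge\Tr\tR^3$.

Fix a smooth $f:\bR\to[0,2M]$ with bounded derivatives and $f(x)=1/x$ for $x\ge1/M$. We split $\ip h{\hR h}=S+Z$ and define $g_\circ$ by
\[
S=\sum_jh_j^2\hat g_j,\qquad Z=\sum_{j\ne k}h_jh_k\hR_{jk},\qquad g_\circ=f(\hL-S).
\]
For symmetric matrices $B,B'$ that depend only on $\hat H$, we have
\begin{equation}\label{e:cov}
\bE_1\big[\ip h{Bh}\ip h{B'h}\big]=\frac{\Tr B\Tr B'+2\Tr BB'}{N^2}+O\Big(\frac1{Nq^2}\Big)\sum_jB_{jj}B'_{jj}.
\end{equation}
In particular $\bE_1Z^2\le2\theta^2$. If $B\ge0$ and $k\ge2$, Rosenthal's inequality for the vector $B^{1/2}h$ gives
\begin{equation}\label{e:rosenthal}
\bE_1\ip h{Bh}^k\le C_k\Big(\frac{\Tr B}N\Big)^k+\frac{C_k}{Nq^{2k-2}}\sum_jB_{jj}^k .
\end{equation}

We write $Y=O_*(a)$ if $\|\one_\hO Y\|_k\le C_ka$ for every $k$, and $Y=o_*(a)$ if all these norms are $o(a)$. Such a statement made ``on $\Omega$'' refers to $\one_\Omega Y$. If $Y=O_*(1)$ and $Y\to0$ in probability, then $Y=o_*(1)$. All random variables built from $H$ below are bounded by a power of $N$, so we may ignore the event $\Omega\setminus\hO$. By Cauchy--Schwarz for $\bE_1$, H\"older's inequality and \eqref{e:event}, any $Y=O_*(1)$ satisfies
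\begin{equation}\label{e:rules}
\big\|\one_\hO\bE_1|ZY|\big\|_2\le C\theta,\qquad \|\one_{\hO\setminus\Omega}Y\|_2\le CN^{-1/2}=o(\theta).
\end{equation}

The following estimates are proved in Appendix \ref{s:app}. They hold for every admissible size, so they also apply to $\hat H$.

\begin{proposition}\label{p:moments}
We have $\ip h{\hR^2h}=O_*(\Gamma)$ and $J=O_*(1)$. There is a deterministic $\epsilon_N\to0$ such that $\bP(\cL>2+\epsilon_N)\le Ce^{-cq}$. On $\Omega$,
\begin{gather}
(R^2)_{11}=O_*(\Gamma),\qquad N\rho_{11}=O_*(1),\qquad g=1+o_*(1),\label{e:moments}\\
N\delta=gJ+O_*(1)(\theta+\hat\Delta),\qquad \delta\|\hR\|=O_*(\theta),\qquad \sigma_w=\hat\sigma_w+O_*(\theta),\label{e:delta}\\
g=g_\circ+O(|Z|)+O_*(\theta^2),\qquad g=g_\circ+Z+o_*(1)(|Z|+\theta).\label{e:g}
\end{gather}
Moreover,
\begin{equation}\label{e:second}
\|\one_\Omega(R_w-\hR_w)e_2\|_{9/4}\le C\theta\sqrt\Gamma,\qquad \|\one_\Omega(g_2-\hat g_2)\|_{9/4}\le C\theta .
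\end{equation}
\end{proposition}

\subsection{Proof of Theorem \ref{t:gauss} and Corollary \ref{c:gauss}}

\begin{proof}[Proof of Theorem \ref{t:gauss}]
The assumptions imply that $\Sigma$ is of order $1/(\sqrt Nq)$, and $\cX/\Sigma\to\mathcal N(0,1)$ by Lindeberg's theorem. Take $\Gamma=N^{3/10}$. Then $\nu=N^{-1/20}\le q^{-2}$ and $\Gamma^{-2}=o(\Sigma)$. On $\mathcal A$,
\[
\frac{N\Gamma^3}4\le\Tr R^3\le k\|R\|^3+\frac{N\Gamma}{\cL-\lambda_k},\qquad \|R\|^3\le C\nu^2N\Gamma^3 .
\]
Hence $0<\cL-\lambda_k\le8\Gamma^{-2}$, and it suffices to prove the theorem with $\cL$ in place of $\lambda_k$.

We first compute $\delta$ up to an error $o(1/(Nq))$. On $\hat{\mathcal A}$ we have $\hat\Delta\le4/\Gamma$ and $\Tr\hat\rho^2\le\|\hat\rho\|\le C\nu^2$. Both quantities are bounded on $\hO$, and $\bP(\hO\setminus\hat{\mathcal A})\le Cq^{-4}$. By \eqref{e:delta}, and by \eqref{e:cov} applied to the off-diagonal part of $\hat\rho$,
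\begin{equation}\label{e:J}
N\delta=gJ+o(1/q),\qquad J=1+\sum_j\Big(h_j^2-\frac1N\Big)N\hat\rho_{jj}+o(1/q).
\end{equation}
In this proof such errors are measured in $L^2$ on $\Omega\cap\hO$.

In particular $J=1+o_*(1)$, and \eqref{e:rho11} gives $N\rho_{11}\le1+o_*(1)$ on $\Omega$. By symmetry, $\bE[\one_\Omega N\rho_{11}]=1+o(1)$. It follows that $\|\one_\Omega(N\rho_{11}-1)\|_2\to0$. Applying this and \eqref{e:moments} to $\hat H$, we find that $N\hat\rho_{jj}$ and $\hat g_j$ are both $1+o_*(1)$. Let $\zeta=\sum_j(h_j^2-1/N)$, which is $O_*(1/q)$ by Rosenthal's inequality. Computing variances conditionally on $\hat H$ gives
\[
J=1+\zeta+o(1/q),\qquad S=N^{-1}\Tr\hR+\zeta+o(1/q).
\]
Put $\hat c=f(\hL-N^{-1}\Tr\hR)$. The argument of $f$ tends to $1$ in probability, and $f'(1)=-1$. So \eqref{e:g} gives $g=\hat c+\zeta+o(1/q)$, and \eqref{e:J} becomes $N\delta=\hat c+2\zeta+o(1/q)$. On the other hand $\cX=\hat\cX+2\zeta/N$. The term $\zeta$ therefore cancels in
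\begin{equation}\label{e:cancel}
\cL-\cX=\hL-\hat\cX+\frac{\hat c}N+o\Big(\frac1{Nq}\Big).
\end{equation}

Let $\Xi=\one_\Omega\tanh((\cL-\cX-L)/\Sigma)$, and choose $L$ by continuity so that $\bE\Xi=0$. By \eqref{e:cancel} and \eqref{e:event}, $\Xi$ is within $o(N^{-1/2})$ in $L^2$ of a function of $\hat H$. The Efron--Stein inequality for the independent blocks $(h_{ij})_{j<i}$ gives
\[
\bE\Xi^2\le\sum_i\|Q_i\Xi\|_2^2=N\|Q_1\Xi\|_2^2\to0 .
\]
Thus $(\cL-\cX-L)/\Sigma\to0$ in probability. Finally $L\to2$, because $\cL\to2$ in probability.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:gauss}]
For the matrix \eqref{e:ER} we have $\Sigma^2=(2+o(1))/(Nd)$ and
\begin{equation}\label{e:rankone}
\frac{A+p}{\sqrt{d(1-p)}}=H+\mathsf f\,\ev\ev^T,\qquad \mathsf f=\sqrt{\frac d{1-p}} .
\end{equation}
By interlacing, $\lambda_2\le(\mu_2+p)/\sqrt{d(1-p)}\le\lambda_1$. Theorem \ref{t:gauss} gives the claim with some deterministic centering. Since $\mathcal N(0,1)$ has the unique median $0$, any median of $\mu_2$ can be used instead.
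\end{proof}

\subsection{Estimates for weighted averages}\label{s:average}

The expectation of \eqref{e:W11} contains averages weighted by functions of the $g_i$. The trivial bounds on them are too large by a power of $N$. We improve them for all weights at once. For $\psi:[0,2M]\to\bC$ and fixed $w$, we define on $\Omega$
\[
V(\psi)=\frac1{\sqrt N}\sum_i\psi(g_i)Re_i,\qquad \fV=\sup_{\|\psi\|_{C^3}\le1}|V(\psi)|,\qquad \fM=\sup_{\|\psi\|_{C^{10}}\le1}\Big|\frac1N\sum_i\psi(g_i)W_{ii}\Big| .
\]
Outside $\Omega$ we set $\fV=\fM=0$.

\begin{proposition}\label{p:average}
We have $\|\fV\|_2\le C\Gamma$ and $\|\fM\|_2\le C$.
\end{proposition}

Let $\psi_l(x)=e^{\ri lx/M}$. By periodic extension, any $\psi\in C^k([0,2M])$ with $k\ge3$ has an expansion
\begin{equation}\label{e:fourier}
\psi=\sum_{l\in\mathbb Z}c_l\psi_l,\qquad |c_l|\le C\|\psi\|_{C^k}(1+|l|)^{-k}.
\end{equation}
The same holds in two variables. The next lemma shows that integrating out one vertex reproduces $\fV$ and $\fM$ with a small factor.

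\begin{lemma}\label{l:integrate}
On $\hO$ we have
\begin{align}
\big|\bE_1[\varphi(g_\circ)\hR h]\big|&\le CN^{-1/2}\big(q^{-1}\hat\fV+\theta\big)\|\varphi\|_{C^3},\label{e:int1}\\
\big|\bE_1[\varphi(g_\circ)\ip h{\hat Wh}]\big|&\le C\big(q^{-2}\hat\fM+N^{-1}\hat\fV^2+\theta^2\big)\|\varphi\|_{C^{10}}.\label{e:int2}
\end{align}
\end{lemma}

\begin{proof}
Normalize $\varphi$ to have norm one in $C^k$, where $k=3$ or $k=10$. Let $\xi,\xi'$ be further independent copies of the entries, also integrated by $\bE_1$. For $m=1,2$ and $x,y\in[0,2M]$, set
\[
\cK_m(x)=N\,\bE_1\big[\xi^m\,\varphi\circ f(\hL-S-\xi^2x)\big],\qquad
\Psi(x,y)=N^2\,\bE_1\big[\xi\xi'\,\varphi\circ f(\hL-S-\xi^2x-\xi'^2y)\big].
\]
Since $\bE\xi=0$, we have $\cK_1(0)=0$, and $\Psi$ vanishes on both axes. Differentiating, and using $N\bE|\xi|^{m+2l}\le Cq^{-m}$ for $l\ge1$, we get
\[
\|\cK_m-\cK_m(0)\|_{C^k}\le Cq^{-m},\qquad \|\Psi\|_{C^{k-1}}\le C .
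\]
For the same reason, after integrating over $\xi,\xi'$ only, these expressions are Lipschitz in $S$ with a bounded constant. Deleting one or two terms of $S$ therefore changes them by $O(1/N)$. Hence, for $i\ne j$,
\[
\bE_1[h_j^m\varphi(g_\circ)]=\frac{\cK_m(\hat g_j)}N+O(N^{-2}),\qquad
\bE_1[h_ih_j\varphi(g_\circ)]=\frac{\Psi(\hat g_i,\hat g_j)}{N^2}+O(N^{-3}).
\]
The vector in \eqref{e:int1} is thus $N^{-1/2}\hat V(\cK_1)+O(N^{-3/2}\|\hR\|)$, which proves \eqref{e:int1}.

Next, $\hat W=\hR P\hR$ with $P=(1+w\Gamma^{-2}\hR)^{-1}-\hat\sigma_w$ and $\|P\|\le1$. So $\sum_j|\hat W_{jj}|\le N\Gamma$ and $\sum_{ij}|\hat W_{ij}|\le N^2\Gamma$. The expectation in \eqref{e:int2} therefore equals
\[
\frac1N\sum_j\cK_2(\hat g_j)\hat W_{jj}+\frac1{N^2}\sum_{ij}\Psi(\hat g_i,\hat g_j)\hat W_{ij}+O(\theta^2).
\]
Since $\Tr\hat W=0$, we may subtract $\cK_2(0)$ in the first term, which is then $O(q^{-2}\hat\fM)$. By \eqref{e:fourier} in two variables, the second term is $N^{-1}\sum_{l,l'}c_{ll'}\hat V(\psi_l)^TP\hat V(\psi_{l'})$, with $|c_{ll'}|\le C(1+|l|+|l'|)^{-9}$. As $|\hat V(\psi_l)|\le C(1+|l|)^3\hat\fV$, this is $O(N^{-1}\hat\fV^2)$.
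\end{proof}

\begin{proof}[Proof of Proposition \ref{p:average}]
Consider the two families
\[
X_i=\one_\Omega\,\psi(g_i)Re_i\quad\text{with }a=\sqrt\Gamma,\qquad\quad X_i=\one_\Omega\,\psi(g_i)W_{ii}\quad\text{with }a=\Gamma .
\]
We split $X_i=Q_iX_i+\bE_iX_i$ and begin with the first part. Let $\|\psi\|_{C^1}\le1$. Since $(B_w)_{22}=\ip{Re_2}{R_we_2}$, Proposition \ref{p:moments}, H\"older's inequality and \eqref{e:rules} give, for both families,
\[
\|X_2\|_2\le Ca,\qquad \|Q_1X_2\|_2\le\|X_2-\hat X_2\|_2\le Ca\theta .
\]
The $Q_i$ are commuting orthogonal projections, so $\bE\ip{Q_iX_i}{Q_jX_j}=\bE\ip{Q_jX_i}{Q_iX_j}$. By symmetry, $\|\sum_iQ_iX_i\|_2^2\le Ca^2(N+N^2\theta^2)$. We apply this to each $\psi_l$ and sum using \eqref{e:fourier}. This yields
\begin{equation}\label{e:FA}
\Big\|\sup_{\|\psi\|_{C^3}\le1}\Big|\frac1N\sum_iQ_iX_i\Big|\,\Big\|_2\le Ca\theta .
\end{equation}

For the first family, $X_1=\one_\Omega\psi(g)g\,(e_1+\tR h)$. The terms proportional to $e_i$ in $\bE_iX_i$ contribute $O(1)$ in total to $V(\psi)$. By \eqref{e:delta} and \eqref{e:g}, uniformly in $\psi$,
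\[
\big|\one_\Omega\psi(g)g\,\tR h-\one_\hO\psi(g_\circ)g_\circ\hR h\big|\le\big(|Z|+\theta+\one_{\hO\setminus\Omega}\big)O_*(\sqrt\Gamma).
\]
Note that $\sqrt N\theta\sqrt\Gamma=\Gamma$. So \eqref{e:rules}, \eqref{e:int1} and \eqref{e:FA} give $\|\fV\|_2\le C\Gamma+Cq^{-1}\|\hat\fV\|_2$. By \eqref{e:iterate}, $\|\fV\|_2\le C\Gamma$. Since also $\fV\le2N\theta$, we obtain
\begin{equation}\label{e:V2}
\|N^{-1}\fV^2\|_2\le C\nu .
\end{equation}

For the second family, put $Y=\ip h{\hat B_wh}/\Gamma$. By \eqref{e:tilde} and \eqref{e:delta}, on $\Omega$ we have $b_w=1+\Gamma Y+O_*(\nu)$ and $g^w=g+O_*(\Gamma^{-1})$. So \eqref{e:W11} becomes
\[
W_{11}=g^2\big(\ip h{\hat Wh}+1-\hat\sigma_w-wgY^2\big)+O_*(\nu).
\]
Using \eqref{e:g} and \eqref{e:rules}, we conclude that
\begin{equation}\label{e:E1X}
\bE_1X_1=\one_\hO\,\bE_1\Big[\psi(g_\circ)g_\circ^2\big(\ip h{\hat Wh}+1-\hat\sigma_w-wg_\circ Y^2\big)\Big]+\cE,\qquad \Big\|\sup_{\|\psi\|_{C^1}\le1}|\cE|\Big\|_2\le C\nu .
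\end{equation}
Together with \eqref{e:int2}, \eqref{e:FA} and \eqref{e:V2}, this gives $\|\fM\|_2\le C+Cq^{-2}\|\hat\fM\|_2$. We conclude by \eqref{e:iterate}.
\end{proof}

\subsection{Proof of Theorem \ref{t:scale}}\label{s:proofscale}

We derive a self-consistent equation for $\sigma=\sigma_1$. Take $\psi=1$ and $w=1$ in \eqref{e:E1X}. By \eqref{e:int2}, \eqref{e:V2} and Proposition \ref{p:average}, the term containing $\hat W$ has $L^2$ norm $O(\nu+q^{-2})$. For the other terms, let
\[
\mathcal B=\hO\cap\{\hL\le2+\epsilon_N\}\cap\Big\{\frac1N\sum_j(\hR^2)_{jj}^4\le q^2\Gamma^4\Big\}.
\]
Proposition \ref{p:moments} gives $\bP(\hO\setminus\mathcal B)\le Cq^{-8}$, so this event contributes $O(q^{-2})$ in $L^2$.

On $\mathcal B$, the conditional mean of $S$ is $1+o(1)$ by \eqref{e:apriori}, and its conditional variance is $O(q^{-2})$. Hence $\bE_1|g_\circ-1|^2=o(1)$ uniformly. By \eqref{e:rosenthal}, $\bE_1Y^4\le C$. Since $\|\hat B_1\|\le N\theta\Gamma^2$, we have $\Tr\hat B_1^2\le\nu(N\Gamma)^2$, and \eqref{e:cov} gives $\bE_1Y^2=\hat\sigma^2+O(\nu+q^{-1})$. Replacing $\hat\sigma$ by $\sigma$ and $\hO$ by $\Omega$, we find
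\[
\big|\bE_1X_1-\one_\Omega(1-\sigma-\sigma^2)\big|\le o(1)+\cE',\qquad \|\cE'\|_2\le C(\nu+q^{-2}),
\]
where the $o(1)$ is deterministic. By symmetry the same holds for every $\bE_iX_i$. On the other hand $\sum_iX_i=0$, so $\|N^{-1}\sum_i\bE_iX_i\|_2\le C\nu$ by \eqref{e:FA}. If $\sigma\notin[1/2,3/4]$, then $|1-\sigma-\sigma^2|\ge1/4$. Chebyshev's inequality now gives, for all $N^{1/4}\le\Gamma\le N^{1/3}$,
\begin{equation}\label{e:sigma}
\bP\big(\Omega\cap\{\sigma\notin[1/2,3/4]\}\big)\le C(\nu^2+q^{-4}).
\end{equation}

If $\sigma\le3/4$, then
\[
N\Gamma/4\le\Tr(B_0-B_1)\le\Gamma^{-2}\Tr R^3\le\Gamma^{-2}\|R\|N\Gamma ,
\]
which gives the two lower bounds in $\mathcal A$. If $\sigma\ge1/2$, then $\Tr R_1^2\ge\sigma^2N\Gamma\ge N\Gamma/4$ by Cauchy--Schwarz, that is, $\cL_{\Gamma/4}\ge\cL_\Gamma+\Gamma^{-2}$. We use this and \eqref{e:sigma} with $4\Gamma$ in place of $\Gamma$. It gives $\cL_\Gamma-\lambda_1\ge(4\Gamma)^{-2}$, which is the upper bound in $\mathcal A$. \qed

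\section{Edge statistics of $H$}\label{s:airy}

In this section we prove Theorem \ref{t:airy}. We use the following criterion of Bourgade and Huang. The uniqueness theorem behind it has a second proof in \cite{Ri}.

\begin{theorem}[{\cite[Theorem 1.12]{BH}}, $\beta=1$]\label{t:BH}
Consider a sequence of random functions on $\bC\setminus\bR$ of the form
\[
s(z)=c_0+\sum_{x\in\mathcal P}\Big(\frac1{x-z}-\frac x{1+x^2}\Big),
\]
where $c_0$ is real and $\mathcal P\subset\bR$ is a multiset with $\sum_{x\in\mathcal P}(1+x^2)^{-1}<\infty$. Suppose that all moments of $s(z)$ are finite. Suppose also that for every $m\ge0$, locally uniformly in $z,z_1,\dots,z_m\in\bC\setminus\bR$,
\begin{equation}\label{e:BH}
\bE\Big[\big(s(z)^2+s'(z)-z\big)\prod_{j=1}^ms(z_j)+2\sum_{j=1}^m\partial_{z_j}\frac{s(z)-s(z_j)}{z-z_j}\prod_{l\ne j}s(z_l)\Big]=o(1)\,\bE\Lambda^{m+2},
\end{equation}
where $\Lambda=1+\max\{|s(z)|,|s(z_1)|,\dots,|s(z_m)|\}$. Then $\mathcal P$ converges in law to the Airy$_1$ process, in the vague topology.
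\end{theorem}

We now formulate our loop equations. A \emph{configuration} is a sequence $x_1\ge x_2\ge\cdots$ in $[-\infty,0)$ with $\sum_ax_a^{-2}=1$. Points at $-\infty$ are ignored in all sums. The configuration of $H$ is
\[
x_a^N=N^{2/3}(\lambda_a-\cL_{N^{1/3}}).
\]
For a function $\phi$ of $x$ we write $\Tr\phi=\sum_a\phi(x_a)$. Given $\gamma\in(0,1]$, let $y\ge0$ solve $\sum_a(y-x_a)^{-2}=\gamma$, and put
\[
r(x)=\frac1{y-x},\qquad \rho=\frac{r^3}{\Tr r^3},\qquad \phi_u=\frac{r^2}{1+ur},\qquad \tau_u=\Tr\phi_u,\qquad \omega=\phi_u-\frac{\tau_u}\gamma r^2 .
\]
Let $\partial$ be the derivative in $x$, with $y$ and all traces held fixed, and let $\nabla\phi=\partial\phi-\rho\Tr\partial\phi$. For a polynomial $F$ in $\tau_{u_1},\dots,\tau_{u_m}$, put $\nabla F=\sum_j(\partial F/\partial\tau_{u_j})\nabla\phi_{u_j}$ and
\begin{equation}\label{e:loop}
\mathfrak L_u(F)=F\Big(1-\frac{\tau_u}\gamma-u\tau_u^2+\Tr\partial\omega-2\Tr(\rho\,\partial\omega)-\frac2\gamma\Tr(r^2\nabla\phi_u)\Big)+2\Tr(\omega\nabla F).
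\end{equation}
For fixed $\gamma$, $F$ and $u,u_j\in\bC\setminus(-\infty,-1]$, this is a bounded function of the configuration. It is continuous for the $\ell^2$ distance between the sequences $(1/x_a)_a$.

\begin{proposition}\label{p:loop}
Fix $\gamma\in(0,1]$, $u,u_1,\dots,u_m\in[0,1]$, a polynomial $F$ and a bounded Lipschitz function $\chi$. For the configuration of $H$, we have $\bE[\chi(\cX/\Sigma)\,\mathfrak L_u(F)]\to0$.
\end{proposition}

\begin{proposition}\label{p:unique}
Suppose that a random configuration satisfies $\bE\,\mathfrak L_u(F)=0$ for all $\gamma\in(0,1]$, all $u,u_j\in[0,1]$ and all $F$. Then $X=\lim_{\gamma\to0}(y-\frac1{4\gamma^2})$ exists almost surely, and $(x_a-X)_{a\ge1}$ has the law of $(\mathsf a_a)_{a\ge1}$. Moreover, with an absolute constant $C$,
\begin{equation}\label{e:rate}
\bE\min\Big\{1,\Big|y-\frac1{4\gamma^2}-X\Big|\Big\}\le C\gamma .
\end{equation}
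\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:airy}]
We have $1/|x_a^N|\le a^{-1/2}$. Any subsequence therefore has a further subsequence along which all the $x_a^N$ and $\cX/\Sigma$ converge jointly in law, to limits $x_a\in[-\infty,-1]$ and $\mathcal G$. By Skorokhod's theorem we may assume almost sure convergence. Put $m_0=1-\sum_ax_a^{-2}\ge0$. For $t\ge0$ we have $(t-x_a^N)^{-2}-(x_a^N)^{-2}=O(ta^{-3/2})$, so by dominated convergence
\[
\sum_a(t-x_a^N)^{-2}\to m_0+\sum_a(t-x_a)^{-2}.
\]
Apply Theorem \ref{t:scale} with $\Gamma=\gamma N^{1/3}$ and $\gamma\le1/4$. With probability at least $1-C\gamma^3-o(1)$, the configuration of $H$ satisfies $y\le x_1^N+4\gamma^{-2}\le4\gamma^{-2}$. The left side above is then at most $\gamma$ at $t=4\gamma^{-2}$. Hence $\bP(m_0>\gamma)\le C\gamma^3$, and $m_0=0$ almost surely.

It follows that $(x_a)$ is a configuration and that $(1/x_a^N)\to(1/x_a)$ in $\ell^2$. Proposition \ref{p:loop} gives $\bE[\chi(\mathcal G)\mathfrak L_u(F)]=0$. For every bounded Lipschitz $\chi\ge1$, we apply Proposition \ref{p:unique} under the probability measure with density proportional to $\chi(\mathcal G)$. This shows that $(x_a-X)$ is an Airy$_1$ process independent of $\mathcal G$.

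For fixed $\gamma$ and $\Gamma=\gamma N^{1/3}$, along our subsequence,
\[
N^{2/3}\Big(\lambda_a-\cL_\Gamma+\frac1{4\Gamma^2}\Big)\to x_a-y+\frac1{4\gamma^2}.
\]
Consider the joint law of the left side, for $a\le k$, and of $\cX/\Sigma$. Compare it with the product of the laws of $(\mathsf a_a)_{a\le k}$ and of $\cX/\Sigma$. The constant in \eqref{e:rate} does not depend on the subsequence. So along the full sequence, the bounded Lipschitz distance between these two laws has upper limit at most $C_k\gamma$. A diagonal argument gives $\gamma_N$.
\end{proof}

Since every limit point $x_k$ is finite, the proof also shows that
\begin{equation}\label{e:tight}
N^{2/3}(\cL_{N^{1/3}}-\lambda_k)\ \text{ is tight for each fixed }k .
\end{equation}

\subsection{Derivation of the loop equations}

Let $\Gamma=\gamma N^{1/3}$ with $\gamma$ fixed, and let $\epsilon=N^{-1/3}$, so that $\theta=\sqrt\gamma\,\epsilon$. The norm $\|R\|$ increases with $\Gamma$. Theorem \ref{t:scale} therefore gives $\|R\|\ge\gamma'^2N^{2/3}/4$ with probability at least $1-C\gamma'^3-o(1)$, for every small $\gamma'>0$. Hence $\Delta\le N\Gamma^2/\|R\|^3\to0$ in probability. By \eqref{e:delta}, for any admissible size,
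\begin{equation}\label{e:deltamicro}
N\delta=J+o_*(1)\quad\text{on }\Omega .
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:loop}]
In this proof $H$ has size $N+1$, and $r,\rho,\tau_u,\omega,F$ refer to the configuration of $\hat H$, which has size $N$. We identify a function of $x$ with the corresponding function of $\hat H$. With $w=\gamma^2u$ we have $r=\epsilon^2\hR$, $\phi_u=\epsilon^4\hat B_w$ and $\omega=\epsilon^4\hat W$. Write $[\phi]=N\ip h{\phi h}$, so that $J=[\rho]$.

If $\phi$ and $\phi'$ are bounded in absolute value by $C(r^2+\rho)$, then $[\phi]=O_*(1)$ and $\phi_{jj}=O_*(1/N)$. So \eqref{e:cov} gives
\begin{equation}\label{e:wick}
\bE_1\big([\phi][\phi']\big)=\Tr\phi\Tr\phi'+2\Tr(\phi\phi')+o_*(1),\qquad \epsilon^{-1}\bE_1\big(Z[\phi]\big)=2\Tr(r\phi)+o_*(1).
\end{equation}

We expand on $\Omega$. Passing from $\hat B_w$ to $\tilde B_w$ increases $y$ by $\epsilon N\delta$. By Taylor's formula and \eqref{e:deltamicro},
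\[
\epsilon^4\tilde B_w=\phi_u-\epsilon[\rho]\,\partial\phi_u+\text{(a function bounded by $o_*(\epsilon)r^2$)}.
\]
By \eqref{e:trace}, $\epsilon^4\Tr(B_w-\tilde B_w)=\epsilon[\partial\phi_u]+o_*(\epsilon)$. Consequently
\begin{equation}\label{e:increment}
b_w=1+\epsilon^{-1}[\phi_u]-[\rho][\partial\phi_u]+o_*(1),\qquad \gamma\sigma_w=\tau_u+\epsilon[\nabla\phi_u]+o_*(\epsilon).
\end{equation}
By \eqref{e:g}, $g^2=g_\circ^2+2Z+o_*(1)(|Z|+\theta)$. Inserting these into \eqref{e:W11}, we get
\begin{equation}\label{e:Wexp}
\begin{split}
W_{11}={}&\epsilon^{-1}(g_\circ^2+2Z)[\omega]+1-\frac{\tau_u}\gamma-u[\phi_u]^2-[\rho][\partial\omega]-\frac1\gamma[\nabla\phi_u][r^2]\\
&+o_*(1)\big(1+|Z|/\epsilon\big).
\end{split}
\end{equation}

Let $F^+$ be the polynomial $F$ evaluated at $\gamma\sigma_{w_j}$, where $w_j=\gamma^2u_j$. By \eqref{e:increment}, $F^+=F+\epsilon[\nabla F]+o_*(\epsilon)$. Since $\Tr W=0$, permutation symmetry gives the exact identity
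\[
\bE\big[\one_\Omega\,\chi(\cX/\Sigma)F^+W_{11}\big]=0 .
\]
We have $\|(\cX-\hat\cX)/\Sigma\|_2\le CN^{-1/2}=o(\epsilon)$, so $\cX$ may be replaced by $\hat\cX$ with an error $o(1)$. We then insert the expansions of $F^+$ and $W_{11}$, replace $\Omega$ by $\hO$ using \eqref{e:rules}, and apply $\bE_1$.

The only term of size $\epsilon^{-1}$ is $F\epsilon^{-1}g_\circ^2[\omega]=Fg_\circ^2\ip h{\hat Wh}$. By \eqref{e:int2} and Proposition \ref{p:average}, its conditional expectation has $L^1$ norm $O(q^{-2}+\Gamma^2/N)=o(1)$. The other terms are computed by \eqref{e:wick}, using $\Tr\rho=1$ and $\Tr\omega=\Tr\nabla\phi_u=0$. Up to $o(1)$ in $L^1$ they give
\[
F\Big(4\Tr(r\omega)+1-\frac{\tau_u}\gamma-u\tau_u^2-2u\Tr\phi_u^2-\Tr\partial\omega-2\Tr(\rho\,\partial\omega)-\frac2\gamma\Tr(r^2\nabla\phi_u)\Big)+2\Tr(\omega\nabla F).
\]
Since $\partial\omega=2r\omega-u\phi_u^2$, this equals $\mathfrak L_u(F)$. It is bounded, so the indicator of $\hO$ can be dropped.
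\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Proposition \ref{p:unique}]
We use the parameter $T=1/(4\gamma^2)$, and put
\[
X_T=y-T,\qquad U=U_T=\gamma^{-3}\Tr r^3,\qquad r_1=r(x_1).
\]
Differentiating $\Tr r^2=\gamma$ gives $\mathrm dy/\mathrm dT=1/U$. We first show that $U$ is close to $1$, so that $X_T$ converges. We then verify \eqref{e:BH} for the points $x_a-X_T$.

\emph{Step 1: convergence of $X_T$.} Since $(\gamma-\tau_u)/u\to\Tr r^3$ uniformly as $u\to0$, the hypothesis extends to $F=(U-1)^{2k-1}$, with $\nabla F=(2k-1)(U-1)^{2k-2}\gamma^{-3}\nabla r^3$. We divide \eqref{e:loop} by $u$ and let $u\to0$. Using $\nabla r^2=0$, we get
\[
\frac1u\Big(1-\frac{\tau_u}\gamma-u\tau_u^2\Big)\to\gamma^2(U-1),\qquad \frac\omega u\to\omega_0=r^2\Big(\frac{\Tr r^3}\gamma-r\Big),\qquad \frac{\nabla\phi_u}u\to-\nabla r^3 .
\]
At the points of the configuration, $|\omega_0|\le r_1^3$, both $|\partial\omega_0|$ and $|\nabla r^3|$ are at most $3r_1r^3$, and both $\rho$ and $r^2/\gamma$ are at most $1$. Hence
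\[
\bE(U-1)^{2k}\le C_k\,\bE\big[\gamma r_1U\,|U-1|^{2k-1}+\gamma^{-2}r_1^4U\,(U-1)^{2k-2}\big].
\]
By H\"older's inequality,
\begin{equation}\label{e:U}
\|U-1\|_{2k}\le C_k\big(\|\gamma r_1U\|_{2k}+\|\gamma^{-1}r_1^2U^{1/2}\|_{2k}\big).
\end{equation}
We have $r_1^2\le\gamma$ and $r_1^3\le\gamma^3U$, so the right side is at most $C_k\gamma^{3/4}\|U\|_{2k}$. This norm is finite because $U\le\gamma^{-3/2}$. Thus $\|U\|_{2k}\le2$ for $T$ large, depending only on $k$. By Cauchy--Schwarz,
\[
\frac1{r_1}=y-x_1\ge\int_{T/2}^T\frac{\mathrm dt}{U_t}\ge\frac{T^2}4\Big(\int_{T/2}^TU_t\,\mathrm dt\Big)^{-1}.
\]
This gives the first of the following bounds, and inserting it into \eqref{e:U} gives the second:
\begin{equation}\label{e:r1}
\|Tr_1\|_k\le C_k,\qquad \|U-1\|_2\le CT^{-3/2}.
\end{equation}
Outside an event of probability $CT^{-3}$, we have $U_{2^jT}\ge1/2$ for all $j\ge0$. Since $\Tr r^3$ decreases in $T$, this implies $U_t\ge1/6$ for all $t\ge T$. Moreover $\mathrm dX_t/\mathrm dt=(1-U_t)/U_t$ and $\bE\int_T^\infty|1-U_t|\,\mathrm dt\le CT^{-1/2}$. Hence $X_T$ converges almost surely, and \eqref{e:rate} holds.

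\emph{Step 2: the equations \eqref{e:BH}.} The function $\bE\,\mathfrak L_u(F)$ is holomorphic in $u,u_j\in\bC\setminus(-\infty,-1]$, so it vanishes on this domain. For $z\in\bC\setminus\bR$, take $u=z-T$ and $t_z(x)=1/(x-X_T-z)$. Then $u\phi_u=r+t_z$. The function
\[
s(z)=\sqrt T+u\tau_u=\sqrt T+\Tr(r+t_z)
\]
has the form required in Theorem \ref{t:BH}, with $\mathcal P=\{x_a-X_T\}$. For fixed $T$ and $z$ it is bounded. Since $1/\gamma=2\sqrt T$, we have the identities
\[
-u\Big(1-\frac{\tau_u}\gamma-u\tau_u^2\Big)=s(z)^2-z,\qquad u\omega=t_z+\cE,\qquad \nabla(u\phi_u)=-t_z^2+\cE_z,
\]
where
\[
\cE=r-2\sqrt T\big(s(z)-\sqrt T\big)r^2,\qquad \cE_z=r^2-\big(\gamma-s'(z)\big)\rho .
\]
Also $-\Tr\partial t_z=\Tr t_z^2=s'(z)$ and $\Tr(t_zt_{z_j}^2)=\partial_{z_j}\frac{s(z)-s(z_j)}{z-z_j}$.

Take $F=\prod_js(z_j)$. Then $-u\,\mathfrak L_u(F)$ is the integrand of \eqref{e:BH} plus error terms. Each error term has a factor $\cE$, $\partial\cE$, $\cE_{z_j}$, $\rho$ or $r^2/\gamma$ inside a trace. Let $|\phi|_k=(\Tr|\phi|^k)^{1/k}$ and $\varepsilon_T=\sqrt\gamma\,(1+Tr_1)+|\rho|_2$. Locally uniformly in $z$,
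\[
|t_z^2|_2\le|t_z|_2^2=\frac{\operatorname{Im}s(z)}{\operatorname{Im}z}\le C\Lambda,\qquad |\cE|_2+|\partial\cE|_1+|\cE_z|_2\le C\Lambda\varepsilon_T,\qquad |r^2/\gamma|_2\le C\varepsilon_T .
\]
By Cauchy--Schwarz, the error terms are bounded by $C(\varepsilon_T+\varepsilon_T^2)\Lambda^{m+1}$. Since $|\rho|_2^2\le\min\{1,r_1^3/(\gamma^3U)\}$, the bounds \eqref{e:r1} show that $\varepsilon_T\to0$ in every $L^k$. H\"older's inequality now gives \eqref{e:BH} as $T\to\infty$.

By Theorem \ref{t:BH}, $\{x_a-X_T\}$ converges in law to the Airy$_1$ process. By Step 1 it converges vaguely to $\{x_a-X\}$ almost surely. So $\{x_a-X\}$ is an Airy$_1$ process, listed in decreasing order.
\end{proof}

\section{Comparison: Proof of Corollary \ref{c:airy}}\label{s:comparison}

Interlacing is too crude on the scale $N^{-2/3}$. We show instead that the top eigenvectors of $H$ are almost orthogonal to $\ev$. In this section $H$ has size $N$ and $\Gamma=N^{1/3}$.

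\begin{proposition}\label{p:iso}
We have $\bE[\one_\Omega|R\ev|^2]=o(\Gamma^2)$.
\end{proposition}

\begin{proof}[Proof of Corollary \ref{c:airy}]
Let $\Pi$ be the projection onto the top $k$ eigenvectors of $H$, and let $\alpha=|\Pi\ev|^2$. Then $\alpha\le(\cL-\lambda_k)^2|R\ev|^2$. By \eqref{e:tight} and Proposition \ref{p:iso}, $N^{2/3}\alpha\to0$ in probability. By Proposition \ref{p:moments} for $\pm H$, we may assume that $\|H\|\le5/2$, and also that $\alpha\le1/2$.

Consider the $(k+1)$-dimensional space of vectors $\mathbf x=\mathbf u+t(1-\Pi)\ev$ with $\Pi\mathbf u=\mathbf u$. Since $t(1-\alpha)=\ip{\mathbf x}\ev-\ip{\mathbf u}\ev$,
\begin{equation}\label{e:minmax}
\ip{\mathbf x}{(H-\lambda_k)\mathbf x}\ge-5t^2(1-\alpha)\ge-20\ip{\mathbf x}\ev^2-20\alpha|\mathbf x|^2 .
\end{equation}
In \eqref{e:rankone} we have $\mathsf f\ge20$. By the min-max principle and interlacing, the $(k+1)$-th largest eigenvalue of $H+\mathsf f\ev\ev^T$ lies in $[\lambda_k-20\alpha,\lambda_k]$. The corollary follows from Theorem \ref{t:airy}.

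Restricting \eqref{e:minmax} to $\ip{\mathbf x}\ev=0$ shows that the $k$-th largest eigenvalue of $H-\mathsf f\ev\ev^T$ lies in the same interval. Applied to $-H$, this gives the statement at the lower edge.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:iso}]
By symmetry, $\bE[\one_\Omega|R\ev|^2]=\sqrt N\,\bE[\one_\Omega\ip{Re_1}{R\ev}]$. We call a term negligible if its $L^1$ norm on $\hO$ is $o(\Gamma^2/\sqrt N)=o(\theta\Gamma^{3/2})$. By \eqref{e:schur},
\[
\ip{Re_1}{R\ev}=g\ip h{\tR^2\ev}+g^2b_0\big(N^{-1/2}+\ip h{\tR\ev}\big).
\]
Let $\ell_m=\ip h{\hR^m\ev}$. On $\hO$ we have $|\hR\ev|\le\hat\fV$, so Proposition \ref{p:average} gives
\[
\|\one_\hO\ell_1\|_2\le\frac{C\Gamma}{\sqrt N},\qquad |\ell_2|\le O_*(\sqrt\Gamma)\,\hat\fV,\qquad \|\one_\hO\ell_3\|_2\le C\sqrt N\Gamma^2,\qquad \|Z\hat\fV\|_2\le C\theta\Gamma .
\]
Expanding $\tR=\hR(1+\delta\hR)^{-1}$, we get on $\Omega$
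\[
\ip h{\tR^2\ev}=\ell_2-2\delta\ell_3+O_*(\theta^2\sqrt\Gamma)\,\hat\fV,\qquad \ip h{\tR\ev}=\ell_1+O_*(\sqrt\Gamma/N)\,\hat\fV .
\]
Now use \eqref{e:g}, \eqref{e:deltamicro}, \eqref{e:rules} and $g^2b_0=\ip h{\hR^2h}+o_*(\Gamma)$. Up to negligible terms, $\one_\Omega\ip{Re_1}{R\ev}$ equals
\[
\one_\hO\Big(g_\circ\ell_2+Z\ell_2-2\ip h{\hat\rho h}\ell_3+\ip h{\hR^2h}\ell_1\Big).
\]
We apply $\bE_1$ to these four terms. The first becomes $\ip{\bE_1[g_\circ\hR h]}{\hR\ev}$, which is negligible by \eqref{e:int1}. The second vanishes. For the last two we use
\[
\big|\bE_1[\ip h{Bh}\ip h{\mathbf b}]\big|=\Big|\bE\xi^3\sum_jB_{jj}\mathbf b_j\Big|\le\frac K{Nq}\Big(\sum_jB_{jj}^2\Big)^{1/2}|\mathbf b| .
\]
By \eqref{e:moments} for $\hat H$ and $\|\hR\|^2\le N\Gamma$, both are bounded by $O_*(\Gamma/(q\sqrt N))\,\hat\fV$, and so they are negligible.
\end{proof}

\appendix

\section{Proof of Propositions \ref{p:event} and \ref{p:moments}}\label{s:app}

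\begin{proof}[Proof of Proposition \ref{p:event}]
Let $S_m=\xi_1^2+\dots+\xi_m^2$ with $m\le N$. Since $\xi^2\le\fc/2$,
\[
\int_{2-\fc/2}^{2-\fc/4}\bP(S_{m-1}\le t<S_m)\,\mathrm dt\le\bE\xi^2\cdot\bP(S_{m-1}\ge2-\fc)\le N^{-2-\fc}.
\]
We can therefore fix $t\in[2-\fc/2,2-\fc/4]$ such that
\begin{equation}\label{e:threshold}
\bP(S_{m-1}\le t<S_m)\le CN^{-2-\fc}\log^2N\quad\text{for all }N-\log^2N\le m\le N .
\end{equation}
Let $\Omega$ be the event that $\max_i\beta_i\le t$ and that the estimate of Theorem \ref{t:locallaw} holds, with right side $(\log N)^{-1/8}$, for all $z=E+\ri\eta$ with $E\ge1$ and $\eta=N^{-5/6}$.

We apply Theorem \ref{t:locallaw} to $\sqrt{N/n}\,H$, with $\kappa$ small. The rescaling changes the estimate by a negative power of $N$. So the event $\{\max_i\beta_i\le t\}\setminus\Omega$ has probability $O(N^{-D})$ for all $D$. A union bound gives $\bP(\Omega)\to1$. The bound on $\bP(\Omega\setminus\hO)$ follows from $\hat\beta_i\le\beta_i$. Up to probability $O(N^{-D})$, the event $\hO\setminus\Omega$ requires $\beta_1>t$, or $\hat\beta_j\le t<\beta_j$ for some $j$. By Definition \ref{d:H} and \eqref{e:threshold}, this proves \eqref{e:event}.

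On $\Omega$, the imaginary part of $N^{-1}\Tr G(E+\ri\eta)$ is bounded below for each fixed $E\in[1,2)$. Hence $\cL>\lambda_1\ge2-o(1)$. Since $\eta\|R\|\le N^{-1/6}$, the spectral decomposition gives
\[
g_i=-(1+O(N^{-1/3}))\operatorname{Re}G_{ii}(\cL+\ri\eta).
\]
Finally, $m_{sc}(\cL+\ri\eta)=-\sm(\cL)+o(1)$ and $\cL-\beta_i\sm(\cL)\ge\fc/5$. This proves \eqref{e:apriori}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:moments}]
\emph{Step 1: the entries of $R^2$.} On $\Omega$ we have $(R^2)_{11}=g^2b_0\le M^2(1+\ip h{\hR^2h})$. Let $a_n=\bE[\one_\Omega((R^2)_{11}/\Gamma)^k]$ with $k\ge2$. By \eqref{e:rosenthal} and $\Tr\hR^2=N\Gamma$, we get $a_n\le C_k+C_kq^{-2}a_{n-1}$. So $a_n\le C_k$ by \eqref{e:iterate}. Using \eqref{e:rosenthal} again, $\ip h{\hR^2h}$ and $b_w$ are $O_*(\Gamma)$.

\emph{Step 2: the shift $\delta$ and the entries of $\rho$.} Since $\Tr R^2=\Tr\hR^2$, the identity \eqref{e:trace} with $w=0$ reads
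\begin{equation}\label{e:shift}
\Tr(\hR^2-\tR^2)=2g\ip h{\tR^3h}+g^2b_0^2 .
\end{equation}
The left side is at least $\delta(1+\delta\|\hR\|)^{-1}\Tr\hR^3$. On $\Omega$, the right side is at most $\|\hR\|O_*(\Gamma)+O_*(\Gamma^2)$. Since $\Tr\hR^3\ge\max\{\|\hR\|^3,N\Gamma^2/2\}$, we get
\[
\frac{\delta\|\hR\|}{1+\delta\|\hR\|}=O_*(\theta^{2/3}).
\]
So $\delta\|\hR\|\le1$ on $\Omega$, outside an event of probability $O(N^{-D})$ for all $D$. Then \eqref{e:rho11} gives $N\rho_{11}\le CJ+O_*(1)$. The argument of Step 1, with $B=N\hat\rho$, shows that $N\rho_{11}=O_*(1)$ on $\Omega$ and $J=O_*(1)$.

Now \eqref{e:shift} gives $N\delta=O_*(1)$, and hence $\delta\|\hR\|=O_*(\theta)$. It follows that the left side of \eqref{e:shift} is $2\delta(1+O_*(\theta))\Tr\hR^3$, and that $\ip h{\tR^3h}=(1+O_*(\theta))\ip h{\hR^3h}$. This proves the formula for $N\delta$ in \eqref{e:delta}. By \eqref{e:tilde} and \eqref{e:trace}, $\Tr(B_w-\hat B_w)=O_*(N\Gamma\theta)$, which is the estimate for $\sigma_w$.

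\emph{Step 3: the location of $\cL$ and the value of $g$.} We have $\beta_1\to1$ in probability, and $1/(E-\sm(E))=\sm(E)$ for $E\ge2$. So \eqref{e:apriori} gives $g=\sm(\cL)+o_*(1)$ on $\Omega$. By symmetry and $\sm(\cL)\le\sm(\hL)$,
\[
(1+o(1))\Gamma=\bE[\one_\Omega(R^2)_{11}]\le\bE\big[\one_\Omega g^2(1+\ip h{\hR^2h})\big]\le\Gamma\big(\bE\,\sm(\hL)^2+o(1)\big).
\]
Since $\sm$ is strictly decreasing on $[2,\infty)$, both $\hL$ and $\cL$ tend to $2$ in probability, and $g=1+o_*(1)$. By \eqref{e:defL}, $\cL-\lambda_1\le2\Gamma^{-1/2}$, so the median of $\lambda_1$ tends to $2$. The eigenvalue $\lambda_1$ is a convex Lipschitz function of independent entries bounded by $K/q$. By Talagrand's inequality, it exceeds its median by $q^{-1/2}$ with probability at most $Ce^{-cq}$. This gives $\epsilon_N$.

By \eqref{e:schur}, on $\Omega$,
\[
1/g=\hL-S-Z+\delta\big(1+\ip h{\hR\tR h}\big),\qquad\text{so}\qquad g=f(\hL-S-Z)+O_*(\theta^2).
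\]
In probability, $\hL-S\to1$ and $Z\to0$. Since $f'$ is bounded and $f'(1)=-1$, the mean value theorem gives \eqref{e:g}.

\emph{Step 4: proof of \eqref{e:second}.} On $\Omega$ we have $(R_w)_{12}=g^wv^w_2$ and
\[
v_2^w=(\hR_wh)_2-\delta\ip{\hR_we_2}{\tR_wh}=(\hR_wh)_2+O_*(\theta^2).
\]
Rosenthal's inequality gives
\[
\bE_1|(\hR_wh)_2|^{5/2}\le C\Big(\frac{(\hR^2)_{22}}N\Big)^{5/4}+\frac C{Nq^{1/2}}\sum_j|(\hR_w)_{2j}|^{5/2}.
\]
On $\hO$, the term $j=2$ contributes $O(1/N)=O(\theta^{5/2})$. So $a_n=\bE[\one_\Omega|v_2^w|^{5/2}]$ satisfies $a_n\le C\theta^{5/2}+Cq^{-1/2}a_{n-1}$. By \eqref{e:iterate}, $\|\one_\Omega v_2^w\|_{5/2}\le C\theta$. Finally, \eqref{e:schur} gives
\[
(R_w-\hR_w)e_2=g^wv_2^w\,v^w-\delta\tR_w\hR_we_2,\qquad g_2-\hat g_2=gv_2^2-\delta(\tR\hR)_{22}.
\]
Here $|v^w|=O_*(\sqrt\Gamma)$. Also $gv_2^2\le g_2\le M$, which implies $gv_2^2\le M|v_2|$. H\"older's inequality now yields \eqref{e:second}.
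\end{proof}

\end{document}
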